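# Lipschitz Truncation in von Neumann Algebras

Claude

*Autonomous unpublished manuscript*

***Résumé*** – Soit $\mathcal M$ une algèbre de von Neumann semi-finie sur laquelle $\mathbb R^d$ agit en préservant la trace. Nous montrons qu'un élément dont les dérivées d'ordre au plus $\ell$ sont intégrables coïncide, hors d'un projecteur de trace au plus $t$, avec un élément pour lequel ces dérivées sont de norme $O(1/t)$. L'énoncé s'étend à toute contrainte différentielle de rang constant.

***Abstract*** – Let $\mathcal M$ be a semifinite von Neumann algebra with a trace-preserving action of $\mathbb R^d$. We show that an element with integrable derivatives up to order $\ell$ agrees, off a projection of trace at most $t$, with an element for which these derivatives have norm $O(1/t)$. The statement extends to every differential constraint of constant rank. It applies to quantum tori, quantum Euclidean spaces and commutators of matrices.

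**Abridged Version**

The Lipschitz truncation theorem, which goes back to Calderón and Zygmund [6], Liu [15] and Acerbi and Fusco [1], can be stated as follows.

**Theorem.** *For $x\in W^{\ell,1}(\mathbb R^d)$ and $t>0$ there is a function $y$ such that*

- (L1) $\ |\{x\ne y\}|\le t$,
- (L2) $\ \|y\|_{W^{\ell,\infty}}\le Ct^{-1}\|x\|_{W^{\ell,1}}$,
- (L3) $\ \|x-y\|_{W^{\ell,1}}\le C\|x\|_{W^{\ell,1}}$.

One restricts $x$ to the set where a maximal function is small and then applies Whitney's extension theorem. Neither step is available when $x$ is an operator. For quantum tori, Xiong, Xu and Yin [21] left open even the DeVore–Scherer interpolation theorem [12], which involves only norm estimates like (L2) and (L3). Moyart [16] has recently obtained such estimates for operator-valued functions and $\ell=1$. They give no counterpart of (L1).

We prove the full truncation theorem for every trace-preserving action of $\mathbb R^d$ on a semifinite von Neumann algebra. Let $\operatorname{rk}$ denote the trace of the support, let $\bar\mu_t$ be the mean of the singular values over $(0,t)$, and put $Jx=(\partial^\gamma x)_{|\gamma|\le\ell}$. If $Jx\in L_1+L_\infty$, we find $y$ with

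- (L1′) $\ \operatorname{rk}J(x-y)\le t$,
- (L2′) $\ \|Jy\|\le C\bar\mu_t(Jx)$,
- (L3′) $\ \|J(x-y)\|_1\le Ct\,\bar\mu_t(Jx)$,

where $C$ depends only on $d$ and $\ell$. To our knowledge this is new even for matrices. For example, given commuting Hermitian matrices $D_1,\dots,D_d$ of any size, every matrix $x$ has a perturbation $y$ with $\operatorname{rank}(x-y)\le n$ and
$$\max_j\|[D_j,y]\|\le \frac{C_d}{n}\sum_j\|[D_j,x]\|_1 .$$

The proof uses a smooth version of Cuculescu's stopping time [11]. Its ingredients are

- a positive weight which is comparable, in the operator order, with its translates,
- a square function estimate obtained from the logarithm of this weight (Lemma 4), and
- two kinds of smooth cutoffs which differ from $1$ by operators of small rank (Lemmas 5 and 6).

---

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We write $L_p=L_p(\mathcal M,\tau)$, $\|\cdot\|=\|\cdot\|_\infty$, and $\mu_t(x)$ for the generalized singular values [13]. Put
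$$\bar\mu_t(x)=\frac1t\int_0^t\mu_s(x)\,ds,\qquad \operatorname{rk}x=\tau(\operatorname{supp}|x|).$$
The rank is subadditive, and $\operatorname{rk}(uxv)\le\operatorname{rk}x=\operatorname{rk}x^*$. One has $\operatorname{rk}x\le t$ if and only if $\mu_t(x)=0$. Both $\mu_t$ and $\operatorname{rk}$ are lower semicontinuous for convergence in measure, and a series with summable ranks converges in measure.

A *field* is an $N$-tuple of measurable operators. We regard it as an operator affiliated with $\mathcal M\oplus\dots\oplus\mathcal M$, which defines its norms, singular values and rank.

Let $\alpha$ be a pointwise weak\* continuous action of $\mathbb R^d$ on $\mathcal M$ which preserves $\tau$, with generators $\partial_1,\dots,\partial_d$. For integrable $\psi$ set $\psi*x=\int\psi(u)\alpha_{-u}(x)\,du$. Bounded Borel functions of $\xi\in\mathbb R^d$ act on $L_2$ by the spectral theorem, with $\partial_j$ corresponding to $i\xi_j$ and convolution by $\psi$ to $\hat\psi$. We use the same letter for a function of $\xi$ and the operator it defines.

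Let $\mathcal S$ be the $*$-algebra of those $x$ for which $u\mapsto\alpha_u(x)$ is smooth in $L_1\cap L_\infty$, and let $\tilde{\mathcal S}=\mathbb C1+\mathcal S$. Then $\tau\circ\partial_j=0$ on $\mathcal S$. Fourier inversion and Duhamel's formula
$$\partial_je^{iwx}=iw\int_0^1e^{ivwx}(\partial_jx)e^{i(1-v)wx}\,dv\tag{1}$$
show that $\tilde{\mathcal S}$ is stable under smooth functions of self-adjoint elements. Since $\partial_jx$ is a norm limit of difference quotients,
$$\operatorname{rk}\partial_jx\le2\operatorname{rk}x\qquad(x\in\tilde{\mathcal S}).\tag{2}$$

Finally, let $\mathcal A=\sum A_\gamma\partial^\gamma$ be a homogeneous differential operator of positive order with constant matrix coefficients. It has *constant rank* if the rank of its symbol $\mathcal A(\xi)$ is the same for all $\xi\in\mathbb R^d\setminus\{0\}$. A field $f\in L_1+L_\infty$ is *$\mathcal A$-free* if $(\mathcal A\psi)*f=0$ for every scalar Schwartz function $\psi$. Derivatives of nonsmooth elements are always taken in this weak sense.

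**1. Proposition.** *Let $f\in L_1+L_\infty$, $g\in L_\infty$ and $\operatorname{rk}(f-g)\le t$. Then $\mu_t(f)\le\|g\|$ and $\|f-g\|_1\le t(\bar\mu_t(f)+\|g\|)$.*

*Proof.* We have $\mu_t(f)\le\mu_t(f-g)+\|g\|=\|g\|$. Also $\mu_s(f-g)$ vanishes for $s\ge t$ and is at most $\mu_s(f)+\|g\|$ for $s<t$. $\square$

So a bound on the rank yields the decompositions needed for real interpolation. Moyart [16] obtains such decompositions for a class of singular integral projections on operator-valued functions. He combines Bourgain's method [4] with the Calderón–Zygmund decompositions of [17, 5]. Norm estimates of this kind can be transferred to quantum tori. Rank estimates cannot be transferred in this way, because the last step is a conditional expectation, which does not preserve small supports.

In the commutative setting, truncations preserving a differential constraint were constructed for closed forms in [19] and for symmetric divergence-free matrices in [3]. The latter paper also raises the question for more general operators.

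Our main result is the following.

**2. Theorem.** *Let $\mathcal A$ have constant rank. There is a constant $C$, depending only on $\mathcal A$, such that for every $\mathcal A$-free field $f\in L_1+L_\infty$ and every $t>0$ there is an $\mathcal A$-free field $g$ with*
$$\operatorname{rk}(f-g)\le t,\qquad\|g\|\le C\bar\mu_t(f),\qquad\|f-g\|_1\le Ct\,\bar\mu_t(f).$$

The constant does not depend on $\mathcal M$, $\tau$ or $\alpha$. By Proposition 1, the best possible bound for $\|g\|$ lies between $\mu_t(f)$ and $C\bar\mu_t(f)$. Below, $C$ denotes varying constants which depend only on $\mathcal A$.

Let $P(\xi)$ be the orthogonal projection onto $\ker\mathcal A(\xi)$, so that $P(0)=1$, and let $Q=1-P$. Fields in $PL_2$ are $\mathcal A$-free.

As in Raiţă's construction of potentials [18], $P$ is rational. Indeed, put $H(\xi)=\mathcal A(\xi)^*\mathcal A(\xi)$ and write $\det(v+H(\xi))=v^{N_0}\Delta_\xi(v)$, where $N_0=\dim\ker\mathcal A(\xi)$ for $\xi\neq0$. Then $q(\xi)=|\xi|^2\Delta_\xi(0)$ is a homogeneous polynomial of some degree $m\ge2$ which is positive for $\xi\ne0$, and $qP=|\xi|^2\Delta_\xi(-H)$. Hence $qP$ and $qQ$ are homogeneous polynomials of degree $m$, and $qQ$ is a polynomial left multiple of $\mathcal A(\xi)$.

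Fix a radial function $0\le\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\int_0^\infty\chi(r\xi)\,dr/r=1$ for $\xi\ne0$, and set
$$\Omega_n(\xi)=\int_{1/n}^n\chi(r\xi)\,\frac{dr}r=\Phi(\xi/n)-\Phi(n\xi).$$
Here $\Phi\in C_c^\infty$ equals $1$ near $0$. The operators $\Omega_n$ are therefore uniformly bounded on $L_1$. The operator $Q\Omega_n$ is convolution with a matrix of Schwartz functions, and it annihilates all $\mathcal A$-free fields.

Most of the work goes into an approximation in $L_2$.

**3. Proposition.** *Let $\Pi$ be $P$ or $Q$. For each field $a\in L_1\cap L_2$ and each $t>0$ there is $\beta\in\Pi L_2$ with*
$$\operatorname{rk}\beta\le t,\qquad\|\Pi a-\beta\|_2\le Ct^{-1/2}\|a\|_1 .$$

It suffices to prove the following statement, with $C$ independent of $n$.

$(*)$ *If $0\le a\in L_1\cap L_\infty$ and $x=(\Omega_n/q)\,a$, there is $z\in\mathcal S$ with $\operatorname{rk}z\le C\tau(a)$ and $\|\partial^\gamma(x-z)\|_2^2\le C\tau(a)$ for $|\gamma|=m$.*

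To deduce the proposition, we may assume by spectral truncation that the field $a$ is bounded. Split each component of $a/\lambda$ into four positive parts, apply $(*)$, and then apply the differential operator with symbol $q\Pi$. By (2) we get $\beta\in\Pi L_2$ with
$$\operatorname{rk}\beta\le C\|a\|_1/\lambda,\qquad \|\Pi\Omega_na-\beta\|_2^2\le C\lambda\|a\|_1.$$
As $n\to\infty$, the difference $\Pi a-\Pi\Omega_na$ tends in $L_2$ to $0$ if $\Pi=Q$, and to the $\alpha$-invariant part $a^\flat$ of $a$ if $\Pi=P$. The field $a^\flat$ is a limit of averages of $a$, so $\|a^\flat\|_1\le\|a\|_1$. The invariant field $a^\flat1_{(\lambda,\infty)}(|a^\flat|)\in PL_2$ therefore approximates $a^\flat$ with the same two bounds. Now take $\lambda=C\|a\|_1/t$ and $n$ large.

We turn to $(*)$. Let $\pi_r(u)=c_d\,r(r^2+|u|^2)^{-(d+1)/2}$ be the Poisson kernel and introduce the weight
$$h(r)=1+\pi_r*a .$$
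Pointwise inequalities for $\pi_r$ give the operator inequalities
$$\begin{gathered}\pm r^{|\gamma|}\partial^\gamma h(r)\le C_\gamma h(r),\qquad\alpha_u(h(r))\le C(1+|u|/r)^{d+1}h(r),\\ h(r')\le K^dh(r)\quad\text{if }K^{-1}\le r'/r\le K.\end{gathered}\tag{3}$$
Averaging a positive operator against a slowly varying weight to obtain such inequalities is a device of Connes [10], developed further by Schrohe, Walze and Warzecha [20].

Put
$$|x|_r=\|h(r)^{-1/2}xh(r)^{-1/2}\|_2,\qquad G(r)=|\partial_rh(r)|_r^2+\sum_j|\partial_jh(r)|_r^2 .$$
By (3), the norms $|\cdot|_r$ and $|\cdot|_{r'}$ are comparable when $r$ and $r'$ are, and $|\alpha_u(x)|_r\le C(1+|u|/r)^{d+1}|x|_r$.

**4. Lemma.** *One has $\int_0^\infty rG(r)\,dr\le\tau(a)$. Moreover, $|\sigma(r\xi)a|_r\le C_\sigma rG(r)^{1/2}$ for every $\sigma\in C_c^\infty(\mathbb R^d\setminus\{0\})$.*

*Proof.* The function $\Psi(r)=\tau(\log h(r))$ takes values in $[0,\tau(a)]$, and
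$$\Psi''=\tau(h^{-1}\partial_r^2h)-|\partial_rh|_r^2 .$$
Now $\partial_r^2h=-\sum\partial_j^2h$, and integration by parts gives $\tau(h^{-1}\partial_j^2h)=|\partial_jh|_r^2$. Hence $\Psi''=-G$. Being concave and nonnegative, $\Psi$ is increasing. So for $0<r'<r''$,
$$\int_{r'}^{r''}(r-r')G(r)\,dr=\Psi(r'')-\Psi(r')-(r''-r')\Psi'(r'')\le\tau(a).$$
This gives the first assertion.

For the second, define a Schwartz function $\psi$ by $\hat\psi(\xi)=-\sigma(\xi)e^{|\xi|}/|\xi|$. Then $\sigma(r\xi)a=\int\psi(u)\,\alpha_{-ru}(r\partial_rh(r))\,du$, and the bound for translates applies. $\square$

Let $\rho\ge5$ be a constant depending only on $d$ and $m$, to be fixed below. Constants $C$ may depend on $\rho$, but the numbered constants $C_1,C_2,C_3$ will not. Put $r_k=r_0\rho^{-k}$ for $k\in\mathbb Z$. Averaging over $r_0\in[n,\rho n]$ with respect to $dr_0/r_0$, we can choose $r_0$ so that $\sum r_k^2G(r_k)\le\tau(a)$. The numbers
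$$\varepsilon_k=r_k^2G(r_k)+r_{k-1}^2G(r_{k-1})+\int_{r_k}^{r_{k-2}}rG(r)\,dr$$
then satisfy $\sum\varepsilon_k\le4\tau(a)$. Write $h_k=h(r_k)$ and choose $\bar k$ with $r_{\bar k}\le1/n$.

We claim that $(*)$ holds once we have elements $\zeta_0,\dots,\zeta_{\bar k}\in\tilde{\mathcal S}$ and a projection $e$ with three properties:

- (Z1) $\ \zeta_k(1-e)=1-e$;
- (Z2) $\ \|h_k^{1/2}\partial^\gamma\zeta_k\|\le Cr_k^{-|\gamma|}$ for $|\gamma|\le m+1$;
- (Z3) $\ \tau(e)\le C\tau(a)$.

Indeed, $x=\sum_{k=1}^{\bar k}x_k$, where
$$x_k=\int_{[r_k,r_{k-1}]\cap[1/n,n]}r^m\,(\chi/q)(r\xi)\,a\ \frac{dr}r .$$
Let $y_k=\zeta_k^*x_k\zeta_k$ and $z=x-\sum y_k$. By (Z1), $(1-e)z(1-e)=0$. Hence $\operatorname{rk}z\le2\tau(e)\le C\tau(a)$.

Lemma 4 gives $|\partial^\gamma x_k|_{r_k}\le Cr_k^{m-|\gamma|}\varepsilon_k^{1/2}$ for $|\gamma|\le m+1$. By (Z2) and the Leibniz rule, $\|\partial^\gamma y_k\|_2$ satisfies the same bound. If $|\gamma|=m$ and $i\le k$, moving one derivative from $y_k$ to $y_i$ yields
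$$|\langle\partial^\gamma y_i,\partial^\gamma y_k\rangle|\le C\rho^{i-k}(\varepsilon_i\varepsilon_k)^{1/2}.$$
Summation gives $\|\partial^\gamma(x-z)\|_2^2\le C\tau(a)$, as claimed.

The $\zeta_k$ will be products of two kinds of cutoffs. The first kind removes the directions in which the weight jumps between two consecutive scales.

**5. Lemma.** *Let $h,h'\in1+\mathcal S$ satisfy $h,h'\ge1$ and $h'\le Kh$. Suppose that $\pm r^{|\gamma|}\partial^\gamma h\le Kh$ and $\pm r^{|\gamma|}\partial^\gamma h'\le Kh'$ for $|\gamma|\le m+1$. Then there is $\theta\in\tilde{\mathcal S}$ such that*

(i) *$\theta^*h\theta\le3h'$, $\ \theta^*h'\theta\le h'$, and $\theta^*(h-ch')\theta\le h-ch'$ whenever $h\ge ch'$;*

(ii) *$\|h^{1/2}(\partial^\gamma\theta)h'^{-1/2}\|\le C_Kr^{-|\gamma|}$ for $|\gamma|\le m+1$;*

(iii) *$\operatorname{rk}(1-\theta)\le4\|h^{-1/2}(h-h')h^{-1/2}\|_2^2$.*

*Proof.* Let $T=h^{-1/2}h'h^{-1/2}$. Choose a smooth $F:\mathbb R\to[0,1]$ with $F=0$ on $(-\infty,1/3]$ and $F=1$ on $[1/2,\infty)$, and put
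$$\theta=h^{-1/2}F(T)h^{1/2}.$$
After conjugation by $h^{-1/2}$, (i) reads $F(T)^2\le3T$, $\ TF(T)^2\le T$ and $(1-cT)F(T)^2\le1-cT$. These inequalities are clear. Chebyshev's inequality for $1-T$ gives (iii).

For (ii), let $U=h^{-1}h'=h^{-1/2}Th^{1/2}$. Differentiating the inverse gives $\|h^{1/2}\partial^\gamma(h^{-1})h^{1/2}\|\le C_Kr^{-|\gamma|}$. Since $\|h^{-1/2}h'^{1/2}\|\le K^{1/2}$, it follows that
$$\|h^{1/2}(\partial^\gamma U)h'^{-1/2}\|\le C_Kr^{-|\gamma|}.$$
The same bound then holds for $\partial^\gamma U$ in the algebra norm $\|x\|_h=\|h^{1/2}xh^{-1/2}\|$. We have $\|e^{iwU}\|_h=1$, so iterating (1) gives
$$\|\partial^\gamma e^{iwU}\|_h\le C_K(1+|w|)^{|\gamma|}r^{-|\gamma|}.$$
On $[0,K]$ write $F(v)=v\int\psi(w)e^{iwv}dw$ with $\psi$ a Schwartz function. Then $\theta=\int\psi(w)e^{iwU}U\,dw$, and the Leibniz rule gives (ii). $\square$

The second kind of cutoff lowers the norm of a positive operator. Its rank is bounded by the trace it removes, up to an energy term.

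**6. Lemma.** *There is $C_1=C_1(d,m)\ge1$ with the following property. Let $b\in\tilde{\mathcal S}$ with $0\le b\le1$ and $\tau(1_{(1/40,1]}(b))<\infty$. Let $s>0$ satisfy $s\|\partial_jb\|\le1/20$ for all $j$. Then there is $\varphi\in\tilde{\mathcal S}$ with $0\le\varphi\le1$ such that*
$$\varphi b\varphi\le\tfrac16,\qquad s^{|\gamma|}\|\partial^\gamma\varphi\|\le C_1\quad(|\gamma|\le m+1),$$
$$\operatorname{rk}(1-\varphi)\le C_1\Big(\tau(b-\varphi b\varphi)+s^2\sum_j\|\partial_jb\|_2^2\Big)<\infty .$$

*Proof.* Let $\nu$ be the dilate by $s$ of a fixed smooth probability density supported in $\{\sum|u_j|\le1\}$. Put $\sigma=s\max_j\|\partial_jb\|_2$. For a projection $p$ of finite trace put
$$B(p)=\int\nu(u)\|p-\alpha_{-u}(p)\|_2^2\,du=2\tau\big(p(1-\nu*p)\big).$$

We first find a spectral projection of $b$ for which $B$ is small, by the argument of Cheeger's inequality. We use two consequences of Connes' joint distribution trick [9, §I]. A Lipschitz function acts on self-adjoint operators with the same Lipschitz constant for $\|\cdot\|_2$. And for positive $x,y\in L_2$,
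$$\int_0^\infty\|1_{(\sqrt v,\infty)}(x)-1_{(\sqrt v,\infty)}(y)\|_2^2\,dv\le\|x-y\|_2\|x+y\|_2 .$$
Let $b'=\min(1,(40b-1)_+)$ and $p_v=1_{(\sqrt v,\infty)}(b')$ for $0<v<1$. Then $\int_0^1\tau(p_v)\,dv=\|b'\|_2^2$, while
$$\int_0^1B(p_v)\,dv\le80\sigma\|b'\|_2\le\tfrac12\|b'\|_2^2+3200\sigma^2 .$$
So some $p=p_v$ satisfies $B(p)\le\frac12\tau(p)+3200\sigma^2$. It also satisfies $p/40\le b\le1/20+p$.

Choose a smooth $F:\mathbb R\to[0,1]$ of compact support, with $F=1$ on $[0,1/40]$ and $F=0$ on $[1/20,\infty)$. Set $\varphi=F(\nu*p)$. The derivative bounds follow from (1). Moreover,
$$b\le\nu*b+\tfrac1{20}\le\tfrac1{10}+\nu*p,$$
so $\varphi b\varphi\le3/20<1/6$.

By Chebyshev's inequality, $\operatorname{rk}(1-\varphi)\le40\tau(p)$. Since $F(v)^2\le2(1-v)$ on $[0,1]$, we have $\tau(p\varphi^2)\le B(p)$. Therefore
$$40\,\tau(b-\varphi b\varphi)\ge\tau\big(p(1-\varphi^2)\big)\ge\tfrac12\tau(p)-3200\sigma^2 .$$
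This gives the rank estimate. $\square$

We now construct the $\zeta_k$. Put
$$\Lambda=40C_1,\qquad C_2=2^{m+1}C_1\sqrt{3\Lambda},\qquad C_3=12d\Lambda C_1^2,$$
and fix $\rho\ge100C_2$ with $\rho^2\ge48C_1C_3$. Let $s_k=\delta r_k$, where $\delta\in(0,1)$ will be chosen shortly. Set
$$\kappa=1-\rho^{-1},\qquad\tilde h_k=h_k-\rho^{-1}h_{k-1}.$$
Since $\pi_{\rho r}\le\rho\pi_r$, we have $\kappa\le\tilde h_k\le h_k$. Also $\tau(\tilde h_k-\kappa)\le\tau(a)$.

For $k\ge1$ let $\theta_k$ be given by Lemma 5 for $(h,h',r)=(h_k,h_{k-1},r_k)$, and let $\theta_0$ correspond to $(h_0,1,r_0)$. The hypotheses hold by (3). By its construction $\theta_0$ is a positive contraction. Writing $h_{k-1}-h_k$ as the integral of $\partial_rh$, we obtain
$$\operatorname{rk}(1-\theta_0)\le4\tau(a),\qquad\operatorname{rk}(1-\theta_k)\le C\varepsilon_k .\tag{4}$$
Start with $\zeta_0=\theta_0$ and define recursively
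$$\eta_k=\theta_k\zeta_{k-1},\qquad b_k=(3\Lambda)^{-1}\eta_k^*\tilde h_k\eta_k,\qquad\zeta_k=\eta_k\varphi_k,$$
where $\varphi_k$ is given by Lemma 6 for $(b,s)=(b_k,s_k)$. We check by induction that Lemma 6 applies, that $1-\zeta_k$ has finite rank, and that
$$\zeta_k^*h_k\zeta_k\le\Lambda,\qquad s_k^{|\gamma|}\|h_k^{1/2}\partial^\gamma\zeta_k\|\le C_2\quad(|\gamma|\le m+1).\tag{5}$$

For $k=0$ this follows from Lemma 5 if $\delta$ is small. Assume it for $k-1$. Then $\eta_k^*h_k\eta_k\le3\Lambda$, so $0\le b_k\le1$. Since $b_k-\kappa/(3\Lambda)\in L_1$ and $\kappa/(3\Lambda)<1/40$, the finiteness hypothesis of Lemma 6 holds. Lemma 5 and the Leibniz rule give
$$s_k^{|\gamma|}\|h_k^{1/2}\partial^\gamma\eta_k\|\le\sqrt3\,C_2/\rho+C\delta\le\tfrac1{50}+C\delta\qquad(0<|\gamma|\le m+1).\tag{6}$$
Differentiating $b_k$ gives, for $p=2$ and $p=\infty$,
$$\|\partial_jb_k\|_p\le\tfrac12\|h_k^{1/2}\partial_j\eta_k\|_p+\|h_k^{-1/2}(\partial_j\tilde h_k)h_k^{-1/2}\|_p .\tag{7}$$
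By (3), (6) and (7), $s_k\|\partial_jb_k\|\le1/100+C\delta$. The constants $C$ so far are independent of $\delta$. We fix $\delta=\delta(d,m)$ so small that this bound and (6) are at most $1/20$.

Lemma 6 now applies. Together with Lemma 5(i) it gives
$$\zeta_k^*h_k\zeta_k=3\Lambda\varphi_kb_k\varphi_k+\rho^{-1}\zeta_k^*h_{k-1}\zeta_k\le\Lambda/2+\Lambda/\rho\le\Lambda .$$
The derivative bound in (5) follows from (6), the Leibniz rule and the definition of $C_2$. This completes the induction and proves (Z2).

Let $e$ be the supremum of the right supports of all $1-\theta_k$ and $1-\varphi_k$ with $k\le\bar k$. Then (Z1) holds, and by (4)
$$\tau(e)\le R+C\tau(a),\qquad R=\sum_{k=1}^{\bar k}\operatorname{rk}(1-\varphi_k)<\infty .$$
For (Z3) it remains to show that $R\le C\tau(a)$. We sum the two terms in the rank estimate of Lemma 6 separately.

For the energy term put
$$E_k=s_k^2\sum_j\|h_k^{1/2}\partial_j\zeta_k\|_2^2,\qquad E_k'=s_k^2\sum_j\|h_k^{1/2}\partial_j\eta_k\|_2^2 .$$
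Terms containing $\partial_j\theta_k$ or $\partial_j\varphi_k$ are estimated by (2) and the inequality $\|x\|_2^2\le\|x\|^2\operatorname{rk}x$. This gives
$$E_0\le C\tau(a),\qquad E_k'\le6\rho^{-2}E_{k-1}+C\varepsilon_k,\qquad E_k\le2E_k'+C_3\operatorname{rk}(1-\varphi_k).$$
Since $12\rho^{-2}\le1/2$, we get $\sum E_k\le2C_3R+C\tau(a)$. Then (7) yields
$$\sum_{k,j}s_k^2\|\partial_jb_k\|_2^2\le\sum_k(E_k'+C\varepsilon_k)\le12C_3\rho^{-2}R+C\tau(a).\tag{8}$$

For the removed trace put $W_k=\tau(\zeta_k^*\tilde h_k\zeta_k-\kappa)$. Since $\zeta_0$ is a contraction, $W_0\le\tau(a)$. The operator $\zeta_k^*\zeta_k-1$ is at least $-1$ and has rank at most $2\tau(e)$, so $W_k\ge-2\tau(e)$. Lemma 5(i) gives $3\Lambda b_k\le\zeta_{k-1}^*\tilde h_k\zeta_{k-1}$, and hence
$$3\Lambda\,\tau(b_k-\varphi_kb_k\varphi_k)\le W_{k-1}-W_k+\tau\big(\zeta_{k-1}^*(\tilde h_k-\tilde h_{k-1})\zeta_{k-1}\big).\tag{9}$$
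The reason for using $\tilde h_k$ in place of $h_k$ is that the combination
$$\tilde h_k-\tilde h_{k-1}=h(r_k)-(1+\rho^{-1})h(r_{k-1})+\rho^{-1}h(r_{k-2})$$
vanishes on affine functions of $r$. By Taylor's formula it equals $\int_{r_k}^{r_{k-2}}w(r)\,\partial_r^2h(r)\,dr$ for a real function $w$ with $|w|\le Cr_k$. As $\partial_r^2h=-\sum\partial_j^2h$, it is of the form $\sum_j\partial_jv_j$ with
$$v_j=-\int_{r_k}^{r_{k-2}} w(r)\,\partial_jh(r)\,dr,\qquad|v_j|_{r_{k-1}}\le Cr_k\varepsilon_k^{1/2}.$$
Integration by parts and (5) now bound the last term of (9) by $C(\varepsilon_kE_{k-1})^{1/2}$. Summing over $k$ gives
$$3\Lambda\sum_k\tau(b_k-\varphi_kb_k\varphi_k)\le2R+C\tau(a)+C(\tau(a)R)^{1/2}\le3R+C\tau(a).\tag{10}$$
Lemma 6, (8) and (10) imply
$$R\le C_1\big(\Lambda^{-1}+12C_3\rho^{-2}\big)R+C\tau(a)\le R/2+C\tau(a).$$
This proves (Z3), and with it Proposition 3. $\square$

*Proof of Theorem 2.* We use duality as in Bourgain's method [4], followed by an iteration of the kind familiar from correction theorems [14]. Normalize so that $\bar\mu_t(f)=1$. Cutting $|f|$ at height $\mu_t(f)$ gives
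$$f=a+b,\qquad\|a\|_1\le t,\qquad\|b\|\le1 .$$
It suffices to find an $\mathcal A$-free $g$ with $\|g\|\le C$ and $\operatorname{rk}(f-g)\le3t$. One then replaces $t$ by $t/3$, notes that $\bar\mu_{t/3}\le3\bar\mu_t$, and applies Proposition 1.

*Step 1. There is a field $c$ with $\|c\|\le C$ and $\|c\|_2\le Ct^{1/2}$ such that $a-c$ is $\mathcal A$-free.*

Let $w=Q\Omega_na=-Q\Omega_nb$. This field lies in $L_1\cap L_\infty$. It belongs to $QL_2$, because $w=Q\Omega_{n'}w$ for large $n'$. For $\beta\in L_1\cap QL_2$ we have
$$|\langle w,\beta\rangle|=|\langle b,\Omega_n\beta\rangle|\le C\|\beta\|_1 .\tag{11}$$
Choose $a'\in L_1\cap L_\infty$ with $\|a'\|_1\le t$, so close to $a$ in $L_1$ that $\|w-Q\Omega_na'\|_1\le t$. Then $w=Qa''$, where $a''=\Omega_na'+w-Q\Omega_na'$ is bounded and $\|a''\|_1\le Ct$.

Proposition 3 gives $\beta\in QL_2$ of rank at most $t$ with $\|w-\beta\|_2\le Ct^{1/2}$. Since $\|\beta\|_1\le t^{1/2}\|\beta\|_2$, (11) gives
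$$\|w\|_2^2\le|\langle w,w-\beta\rangle|+|\langle w,\beta\rangle|\le Ct^{1/2}\|w\|_2+Ct .$$
Hence $\|w\|_2\le Ct^{1/2}$.

Next let $v=v_1+v_2\in QL_2$ with $\|v_1\|_1+t^{1/2}\|v_2\|_2\le1$. Proposition 3 applied to $v_1$ gives a new $\beta\in QL_2$ of rank at most $t$ with $\|v-\beta\|_2\le Ct^{-1/2}$. Multiplying the identity $\beta=v_1+v_2-(v-\beta)$ on the right by the support of $|\beta|$ shows that $\|\beta\|_1\le C$. By (11) and the bound on $\|w\|_2$, we get $|\langle v,w\rangle|\le C$.

The Hahn–Banach theorem extends this functional from $QL_2$ to $L_2$, with the same bound for the norm $\inf(\|v_1\|_1+t^{1/2}\|v_2\|_2)$. The extension is represented by a field $c_n$ with
$$\|c_n\|\le C,\qquad\|c_n\|_2\le Ct^{1/2},\qquad Qc_n=Q\Omega_na .$$
Let $c$ be the weak limit in $L_2$ of a subsequence. For a Schwartz function $\psi$ we have $(\mathcal A\psi)*c_n=(\mathcal A\psi)*\Omega_na$. The right side tends to $(\mathcal A\psi)*a$ in $L_1$, because $\mathcal A\psi$ has integral zero. Thus $a-c$ is $\mathcal A$-free, and so is the bounded field $b+c$.

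*Step 2. There is $f_0\in PL_2$ with $\|f_0\|_2\le Ct^{1/2}$ and $\operatorname{rk}(a-c-f_0)\le t$.*

Write $a=\sum_{i\ge1}a_i$ with $a_i\in L_1\cap L_\infty$ and $\|a_i\|_1\le C4^{-i}t$. Proposition 3 gives $\beta_i\in PL_2$ with
$$\operatorname{rk}\beta_i\le2^{-i}t,\qquad\|Pa_i-\beta_i\|_2\le C2^{-3i/2}t^{1/2}.$$
Put $f_0=\sum(Pa_i-\beta_i)-Pc$ and $u_j=a_1+\dots+a_j-c$. Then $u_j\to a-c$ and $Pu_j\to f_0+\sum\beta_i$ in measure. It remains to see that $Qu_j\to0$ in measure.

By Step 1, $Q\Omega_nu_j=-\sum_{i>j}Q\Omega_na_i$. Apply Proposition 3 to each $\Omega_na_i$ with rank $2^{-i}t$. This writes $Q\Omega_nu_j$ as a field of rank at most $2^{-j}t$ plus a field of $L_2$-norm at most $C2^{-3j/2}t^{1/2}$. Hence $\mu_{2^{1-j}t}(Q\Omega_nu_j)\le C2^{-j}$. Letting $n\to\infty$ gives the same bound for $Qu_j$, as required.

*Step 3. If $f_0\in PL_2$ and $\|f_0\|_2^2\le\lambda^2t$, there is an $\mathcal A$-free field $g'$ with $\|g'\|\le C\lambda$ and $\operatorname{rk}(f_0-g')\le2t$.*

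Let $\mathcal K=\{v\in PL_2:\|v\|\le1\}$, let $K$ be a large constant, and let $g_0$ be the point of $K\lambda\mathcal K$ nearest to $f_0$ in $L_2$. For $v\in\mathcal K$,
$$K\lambda\operatorname{Re}\langle f_0-g_0,v\rangle\le\operatorname{Re}\langle f_0-g_0,g_0\rangle\le\lambda^2t/4 .$$
In the Hilbert space $PL_2$, the set $\mathcal K$ is the polar of $\{Pu:u\in L_1\cap L_2,\ \|u\|_1\le1\}$. By the bipolar theorem, $f_0-g_0$ is an $L_2$-limit of fields $Pu$ with $\|u\|_1\le\lambda t/(4K)$. If $K$ is large enough, depending only on $\mathcal A$, Proposition 3 therefore gives
$$f_0=g_0+\beta+f_1,\qquad\operatorname{rk}\beta\le t,\qquad f_1\in PL_2,\qquad\|f_1\|_2^2\le(\lambda/2)^2(t/2).$$
Repeat the argument with $(f_1,\lambda/2,t/2)$, and so on. We obtain $g_i\in PL_2$ with $\|g_i\|\le2^{-i}K\lambda$. The remainders $f_i$ tend to $0$ in $L_2$, and the ranks sum to at most $2t$. So $g'=\sum g_i$ has the stated properties.

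Apply Step 3 to the field $f_0$ of Step 2 and set $g=b+c+g'$. Then $g$ is $\mathcal A$-free, $\|g\|\le C$ and $\operatorname{rk}(f-g)\le3t$. $\square$

For $\ell\ge1$ let $W^\ell_p$ be the space of $x$ with $Jx=(\partial^\gamma x)_{|\gamma|\le\ell}\in L_p$, normed by $\|Jx\|_p$.

**7. Corollary.** (i) *If $Jx\in L_1+L_\infty$ and $t>0$, there is $y$ satisfying* (L1′)–(L3′).

(ii) *With constants depending only on $d$ and $\ell$, the $K$-functional satisfies*
$$K(t,x;W_1^\ell,W_\infty^\ell)\asymp\int_0^t\mu_s(Jx)\,ds .$$

(iii) *If $x\in W_1^\ell$ and $t>0$, there is $y$ such that $u\mapsto\alpha_u(y)$ is of class $C^\ell$ in operator norm, $\operatorname{rk}J(x-y)\le t$ and $\|Jy\|\le Ct^{-1}\|Jx\|_1$.*

Part (ii) is the DeVore–Scherer formula of every order, as sought in [21]. Part (iii) is a noncommutative form of Liu's theorem [15].

*Proof.* (i) Let $\mathbb R^{1+d}$ act on $\mathcal M\otimes M_2$, the new variable $u_0$ acting by conjugation with $\operatorname{diag}(e^{iu_0},1)$. Then $\partial_0$ is multiplication by $i$ on the upper right corner. The field $f=(\partial^\gamma(x\otimes e_{12}))_{|\gamma|=\ell}$ has the same singular values as $Jx$. Writing $1_j$ for the unit multi-indices, it satisfies
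$$\partial_jf_{\gamma+1_{j'}}=\partial_{j'}f_{\gamma+1_j}\qquad(|\gamma|=\ell-1,\ 0\le j,j'\le d).$$
For $\xi\neq0$ the kernel of the symbol of this system is the line spanned by $(\xi^\gamma)_\gamma$, so the system has constant rank.

Take $g$ from Theorem 2 and let $i^\ell y$ be the upper right entry of $g_{(\ell,0,\dots,0)}$. The equations with $j'=0$ show that the upper right entry of $g_{(\gamma_0,\gamma')}$ is $i^{\gamma_0}\partial^{\gamma'}y$. Passing to a corner increases neither ranks nor norms, so (i) follows.

(ii) The upper bound follows from (L2′) and (L3′). The lower bound holds because the integral equals $K(t,Jx;L_1,L_\infty)$.

(iii) Put $x_1=x$. Given $x_i\in W_1^\ell$, part (i) with $2^{-i}t$ gives $y_i\in W_1^\ell\cap W_\infty^\ell$ with $\|Jy_i\|\le C2^it^{-1}\|Jx_i\|_1$. Choose a probability density $\psi_i\in C_c^\infty$ such that $x_{i+1}=y_i-\psi_i*y_i$ satisfies $\|Jx_{i+1}\|_1\le4^{-i}\|Jx\|_1$. The series $y=\sum\psi_i*y_i$ of smooth elements converges in norm together with its derivatives up to order $\ell$. Finally, $J(x-y)=\sum J(x_i-y_i)$ in measure. $\square$

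Now let $D_1,\dots,D_d\in\mathcal M$ be commuting self-adjoint operators and write $[D,x]=([D_j,x])_j$. For a bounded Borel function $F$ on $\mathbb R^d$, its commutator modulus of continuity relative to $D$ is
$$\omega_F(\lambda)=\sup\{\|[F(D),y]\|:\ \|y\|\le1,\ \|[D,y]\|\le\lambda\}.$$

**8. Corollary.** *For every contraction $x\in\mathcal M$ and every $t>0$ there is $y\in\mathcal M$ with*
$$\operatorname{rk}(x-y)\le t,\qquad\|y\|\le C_d,\qquad\|[D,y]\|\le C_d\,\bar\mu_t([D,x]).$$
*Consequently, for every $F$,*
$$\mu_{2t}([F(D),x])\le C_d\,\omega_F\big(\bar\mu_t([D,x])\big).$$

*Proof.* If $[D,x]=0$, take $y=x$. Otherwise put $\lambda=\bar\mu_t([D,x])$ and apply Corollary 7(i) with $\ell=1$ to $\alpha_u=\operatorname{Ad}e^{iu\cdot D/\lambda}$. For this action $\bar\mu_t(Jx)\le2$, which gives the first assertion. The second follows from Proposition 1, since $[F(D),x-y]$ has rank at most $2t$. $\square$

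**9. Remark.** Aleksandrov and Peller [2] proved singular value estimates of this kind for Hölder-type function classes. Corollary 8 needs no smoothness of $F$.

It also contains the known weak type estimate of [7, 8] for matrices, conjectured by Nazarov and Peller. Suppose $\|[D,x]\|_1\le1$. Then $\|[D,y]\|\le C/t$, and Proposition 1 gives $\|[D,y]\|_1\le C$, so $\|[D,y]\|_2\le Ct^{-1/2}$. If $F$ is $1$-Lipschitz, then $\|[F(D),y]\|_2\le\|[D,y]\|_2$, as one sees in a joint eigenbasis. Hence $\mu_{3t}([F(D),x])\le C/t$.

**10. Remark.** The mean $\bar\mu_t$ in (L2′) cannot be replaced by $\mu_{ct}$ for any fixed $c>0$. On the circle, smooth the indicator of a half circle on a scale much smaller than $t$. The resulting $x$ has $\mu_{ct}(Jx)\le1$. For small $t$, every $y$ satisfying (L1′) has Lipschitz constant at least a fixed multiple of $1/t$.
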